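\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mypara}[1]{\medskip\noindent{\sffamily\bfseries #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mbox{\sc opt}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\cl}{cl}

\title{Sublogarithmic Load Balancing of Temporary Jobs\\ with Constant Migration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $J$ be a set of jobs to be run on $n$ machines, where each job has a size and a set of admissible machines. The restricted-assignment problem asks to place every job on an admissible machine so that the maximum load is small.

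We study this problem when jobs arrive and depart online and may be moved between machines. An algorithm has \emph{migration}~$\rho$ if the total size it moves is at most $\rho$ times the total size that has arrived. In 1993 Phillips and Westbrook obtained competitive ratio $O(\log n)$ with constant migration. We show that the right answer is a small power of $\log\log n$.
\begin{itemize}
\item For every integer $k\geq 1$ we give a deterministic polynomial-time algorithm with migration $O(k^2)$ whose maximum load is always within a factor $O(k^{12}(\log\log n)^{1/k})$ of the current optimum. Hence constant migration suffices for ratio $O((\log\log n)^{\eps})$, for any fixed $\eps>0$. Ratio and migration can also both be made polynomial in $\log\log\log n$.
\item Migration $\rho$ forces ratio $\Omega((\log\log n)^{1/(3\rho+7)}/\rho^2)$, even for unit-size jobs.
\end{itemize}
\end{abstract}

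\section{Introduction}

\mypara{Load balancing of temporary jobs.}
Consider $n$ machines and a set of jobs that changes over time. Job~$j$ has a \emph{size} $p_j>0$ and a non-empty set $A_j$ of \emph{admissible} machines. Both are revealed when the job arrives, but its departure time is not. After every arrival or departure, each job that is present must be assigned to an admissible machine. The \emph{load} of a machine is the total size of its jobs, and we want the maximum load to be small.

If jobs cannot be moved, the best competitive ratio is $\Theta(\log n)$ when there are no departures~\cite{ANR}. With departures it is $\Theta(\sqrt n)$, measured against an offline schedule that cannot move jobs either~\cite{ABK,AKPPW}. Phillips and Westbrook~\cite{PW} showed that a constant amortized amount of reassignment brings the ratio back to $O(\log n)$. For unit-size jobs, Westbrook~\cite{W} obtained a constant ratio with $O(\log n)$ reassignments per job. Awerbuch \emph{et al.}~\cite{AAPW} gave logarithmic bounds on both quantities for the more general routing problem.

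Without departures one can do much better. Gupta, Kumar and Stein~\cite{GKS} achieve a constant ratio with $O(1)$ amortized reassignments for unit-size jobs, and Krishnaswamy, Li and Suriyanarayana~\cite{KLS} give strong bounds even for unrelated machines. The latter paper also shows that, with departures and arbitrary sizes, a constant ratio requires polynomially many reassignments per job. For this reason we charge a reassignment by the size of the job. A different approach, taken by Bhattacharya \emph{et al.}~\cite{BBLS}, is to compare the reassignments to those of an offline algorithm; this loses logarithmic factors as well.

One special case with departures has seen rapid progress. If all jobs have unit size and two admissible machines, we obtain the dynamic edge-orientation problem of Brodal and Fagerberg~\cite{BF}. Its logarithmic barrier was recently broken by Hiken and Wein~\cite{HW}, and further improvements followed~\cite{LL,IL}. A constant number of flips per update is now known to be impossible for constant out-degree~\cite{LB}. For edge orientation it suffices to construct a good offline solution, since the online algorithm of~\cite{BF} matches it up to constant factors. We know of no such reduction for large admissible sets. As far as we are aware, it has remained open whether ratio and migration can both be $o(\log n)$ in the general problem, even for unit-size jobs.

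\mypara{Our contribution.}
We first fix the two measures. Let $\opt$ denote the smallest maximum load of any assignment of the jobs that are currently present.

\begin{definition}
An algorithm is \emph{$c$-competitive} if its maximum load is at most $c\cdot\opt$ after every update. It has \emph{migration $\rho$} if, on every sequence of updates that starts from the empty set, we have $\sum_j m_j p_j\leq\rho\sum_j p_j$. Here $m_j$ is the number of times job~$j$ is reassigned, and the sums are over all jobs that have arrived.
\end{definition}

For unit-size jobs, $\rho$ is the amortized number of reassignments per job. Throughout the paper logarithms have base~2 and $n\geq 16$. Our results are as follows.
\begin{itemize}
\item In Section~\ref{sec:alg} we present, for every integer $k\geq1$, a deterministic algorithm that is $O(k^{12}(\log\log n)^{1/k})$-competitive and has migration $O(k^2)$. It handles arbitrary sizes and admissible sets. Its analysis rests on two combinatorial lemmas about sets of integers, which we prove in Section~\ref{sec:patterns}.
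\item In Section~\ref{sec:lb} we show that a power of $\log\log n$ is unavoidable. Thus, for every sufficiently large constant migration, the optimal competitive ratio is $(\log\log n)^{\Theta(1)}$.
\end{itemize}

The algorithm evicts all jobs from a machine as soon as that machine is overloaded, as in~\cite{BF}. An evicted job works through a short list of candidate machines. It renews the list by choosing machines that few jobs have chosen recently, a rule similar to LRU-$K$ paging~\cite{OOW}. We show that the eviction times of a job that is evicted often must contain a \emph{pattern}, and that each machine takes part in few patterns. The evictions can then be charged either to a chosen machine or, by Hall's condition, to the admissible set as a whole. To find a pattern we repeatedly replace a sequence by the scales of its gaps, in the spirit of deterministic coin tossing~\cite{CV}.

\section{Patterns in sets of time steps}
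\label{sec:patterns}

Fix integers $k\geq1$, $L\geq2$ and $B\geq2$ with $B^k\geq\log L$. A \emph{window} of \emph{height}~$z$ is a set of integers of the form $[i2^z,(i+1)2^z)$, where $i,z\geq0$ are integers. We identify a \emph{time step} $\tau\geq0$ with the window $\{\tau\}$ of height~0. Under inclusion the windows form a binary tree. Let $x\vee y$ be the smallest window containing the windows $x$ and~$y$. For a finite set $X$ of windows, let $\cl(X):=\{x\vee y: x,y\in X\}$. As is well known for lowest common ancestors, $\cl(X)$ is closed under~$\vee$ and $|\cl(X)|\leq2|X|$.

\subsection{A set contains few patterns}

Let $\nu(z)$ be the exponent of the largest power of~2 dividing~$z$, with $\nu(0)=\infty$. Let $\cP$ be the set of pairs $(s,t)$ of non-negative integers for which there is a $\lambda\in\{1,B,\ldots,B^{k-1}\}$ that divides both $s$ and $t$ and satisfies $0\leq t-s\leq4B^2\lambda$. Any given integer lies in $[s,t]$ for at most $k(4B^2+1)^2$ pairs $(s,t)\in\cP$.

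\begin{definition}
A \emph{pattern} is a triple $(Z,a,b)$, where $Z$ is a window of some height~$z$ and either
\begin{itemize}
\item $(a,b)=(\infty,1)$, in which case the pattern is called \emph{simple}, or
\item $\{a,b\}=\{12\cdot2^s,\,12\cdot2^t\}$ for a pair $(s,t)\in\cP$ with $s=\nu(z)$.
\end{itemize}
Let $U$ be the window of height $z+b$ containing~$Z$. An \emph{inner witness} of the pattern is a window inside $Z$ of height at least $z-9a$. An \emph{outer witness} is a window inside $U\setminus Z$. The pattern \emph{occurs} in $X$ if $\cl(X)$ contains an inner witness and an outer witness.
\end{definition}

\begin{lemma}\label{lem:few}
There is a number $\Lambda=O(kB^4)$, with $\Lambda\geq1$, such that at most $\Lambda|X|$ patterns occur in any finite set $X$ of windows.
\end{lemma}
\begin{proof}
Suppose $(Z,a,b)$ occurs in $X$, with inner witness~$x$ and outer witness~$y$. Let $x^*$ be the join of all members of $\cl(X)$ inside~$Z$, and let $\alpha$ be its height. The window $x\vee y\in\cl(X)$ strictly contains $Z$ and lies inside~$U$. Hence there is a smallest member of $\cl(X)$ strictly containing~$x^*$, and its height $\beta$ satisfies
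\[
z-9a\leq\alpha\leq z<\beta\leq z+b.
\]
There are at most $2|X|$ choices for~$x^*$. Fix one. This determines $\alpha$ and $\beta$, and then $z$ determines~$Z$. It remains to show that there are $O(kB^4)$ choices for $(z,a,b)$.

A simple pattern has $z=\beta-1$, so consider a non-simple pattern with pair $(s,t)$. Let $z_0$ be the integer in $[\alpha,\beta)$ that maximizes~$\nu$, and let $g:=\lfloor\log(\beta-\alpha)\rfloor$. If $z=z_0$, then $s=\nu(z_0)$. Otherwise $z$ and $z_0$ are distinct multiples of~$2^s$, so
\[
2^s\leq\beta-\alpha\leq9a+b\leq120\cdot2^t,
\]
which gives $s\leq g\leq t+6$. In both cases $[s,t]$ contains one of the eight numbers $\nu(z_0),g-6,\ldots,g$. This leaves $O(kB^4)$ choices for $(s,t)$.

Given $(s,t)$, we have $a=12\cdot2^s$ or $b=12\cdot2^s$. In the first case $z\in[\alpha,\alpha+108\cdot2^s]$, and in the second case $z\in[\beta-12\cdot2^s,\beta)$. Since $2^s$ divides~$z$, only $O(1)$ values of $z$ are possible.
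\end{proof}

\subsection{A long sequence determines a pattern}

We now show that any $O(k)$ consecutive terms of an increasing sequence determine a pattern. An online algorithm does not know this pattern in advance, so we also show that it can be anticipated by looking at a few nested families of sets.

\mypara{Zones, stamps and scans.}
A \emph{time zone} is an interval of time steps. For a window~$Z$ and an integer~$e$, the \emph{tree zone} $D(Z,e)$ is the set of all windows inside $Z$ of height at least~$e$. A \emph{stamp} is a pair $(\tau,W)$ of a time step and a window. It \emph{lies in} a time zone if $\tau$ belongs to the zone, and it lies in a tree zone if $W$ belongs to the zone.

Consider a sequence $\tau_0<\tau_1<\cdots$ of time steps in $[0,2^L)$. For $i\geq1$ define $I_i:=[\tau_{i-1},\tau_i]$ and $W_i:=\tau_{i-1}\vee\tau_i$, and put $W_0:=\{\tau_0\}$. Let $d_i$ be the height of~$W_i$. The \emph{stamp of $\tau_i$} is $(\tau_i,W_i)$.

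The \emph{scans of $\tau_i$} are at most $k+2$ families of zones. The \emph{time scan} consists of the time zones $[x,\tau_i]$ with $0\leq x\leq\tau_i$. Each of the other scans is given by a non-increasing function~$f$. It consists of the zones $D(Z,f(z))$, where $Z$ ranges over the windows with $W_i\subseteq Z\subseteq[0,2^L)$ and $z$ is the height of~$Z$. We use the following functions.
\begin{itemize}
\item The \emph{cone scan} has $f(z):=z-12(z-d_i)$.
\item Suppose $i\geq3$ and $|d_i-d_{i-3}|\geq3$, and let $\sigma:=\lfloor\log(|d_i-d_{i-3}|/3)\rfloor$. For each $\lambda\in\{1,B,\ldots,B^{k-1}\}$ there is a \emph{flat scan} with $f(z):=d_i-12\cdot2^t$, where $t:=\lambda(\lceil\sigma/\lambda\rceil+B^2)$.
\end{itemize}
The zones of each scan are nested, and the scans of $\tau_i$ depend only on $\tau_0,\ldots,\tau_i$.

\mypara{Oriented patterns.}
An \emph{oriented pattern} is a pattern $(Z,a,b)$ together with a side, left or right. Its \emph{inner site} is the time zone $Z$ if the pattern is simple, and the tree zone $D(Z,z-a)$ otherwise. Its \emph{outer site} is the time zone formed by the part of $U\setminus Z$ on the given side of~$Z$.

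If the side is right, we use ``first'' for ``inner'' and ``second'' for ``outer'', both for sites and for witnesses, and the \emph{anchor} of the oriented pattern is $\max Z$. If the side is left, then ``first'' means ``outer'', ``second'' means ``inner'', and the anchor is $\min Z$.

\begin{lemma}\label{lem:exists}
Let $h:=18k+17$. Take any $h+1$ consecutive terms of the sequence, and renumber them as $\tau_0,\ldots,\tau_h$. Then there are an oriented pattern~$\pi$ whose anchor is in $[\tau_0,\tau_h]$, indices $0\leq i_1<i_2\leq\min(i_1+8,\,h-3)$, and zones $Y_1,Y_2$ such that the following holds for $r=1,2$.
\begin{enumerate}[(i)]
\item $Y_r$ belongs to a scan of $\tau_{i_r}$, and every member of $Y_r$ is an $r$-th witness of~$\pi$.
\item The stamp of $\tau_{i_r}$ lies in the $r$-th site of~$\pi$. Every stamp $(\tau,W)$ with $\tau\leq\tau_{i_r}$ that lies in this site also lies in~$Y_r$.
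\item If a finite set $X$ of time steps meets each of $I_{i_r+1},I_{i_r+2},I_{i_r+3}$, then $\cl(X)$ contains an $r$-th witness of~$\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i\geq1$, the step $\tau_i$ lies in the right half of $W_i$ and in the left half of $W_{i+1}$. Hence one of these two windows strictly contains the other.

First suppose that $W_{i-1}\subset W_i\supset W_{i+1}$ for some $2\leq i\leq h-4$. Then $I_{i-1}$ lies in the left half $Z$ of~$W_i$, and $I_{i+1}$ lies in the right half. The lemma holds for the simple pattern $(Z,\infty,1)$ oriented to the right, with $i_1=i-2$, $i_2=i$, $Y_1=[\min Z,\tau_{i-2}]$ and $Y_2=[\max Z+1,\tau_i]$.

Otherwise the heights of $W_1,\ldots,W_{h-3}$ first decrease and then increase. Put $m:=3k+2$. Since $h-3=2(3m+1)$, the heights of some $3m+1$ consecutive windows are strictly monotone. Call this run \emph{growing} if the heights increase with time, and \emph{shrinking} otherwise. List its windows by size as $V_0\subset V_1\subset\cdots\subset V_{3m}$, and let $I'_\ell\subseteq V_\ell$ be the interval that defines~$V_\ell$. In a growing run, $V_\ell$ lies in the left half of $V_{\ell+1}$, while $I'_{\ell+2}$ starts in the right half. A shrinking run is symmetric. Therefore
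\begin{equation}\label{eq:side}
\mbox{for $\ell'\geq\ell+2$, the interval $I'_{\ell'}$ lies to the right (growing) or left (shrinking) of $V_\ell$.}
\end{equation}
Let $e_i$ be the height of $V_{3i}$. For $1\leq i\leq m$ we have $3\leq e_i-e_{i-1}\leq L$. Define the integer $s_i$ by
\[
3\cdot2^{s_i}\leq e_i-e_{i-1}<6\cdot2^{s_i}.
\]
Then $s_i\geq0$ and $s_i+1<\log L\leq B^k$.

For $2\leq i<m$, the \emph{inner step} for $i$ is the right endpoint of the earliest of the four intervals $I'_{3i-6},\ldots,I'_{3i-3}$. The window in its stamp has height $d=e_{i-2}$ in a growing run, and $d=e_{i-1}$ in a shrinking run.

\medskip\noindent\emph{Claim.} There are an index $2\leq i<m$, a pattern $(Z,a,b)$ with $Z\supseteq V_0$ of height~$z$, and a cone scan or flat scan of the inner step for~$i$, with function~$f$, such that
\begin{equation}\label{eq:claim}
z-a\leq e_{i-2},\qquad e_{i-1}\leq z\leq e_i,\qquad e_{i+1}\leq z+b,\qquad z-9a\leq f(z)\leq z-a.
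\end{equation}

\noindent To prove the claim we distinguish two cases.

\medskip\noindent\emph{Case I: $s_{i-1}\leq s_i$ for some $2\leq i\leq2k+2$.}
Write $u_i:=s_i-s_{i-1}+1$, so that $u_i\geq1$. As long as $u_{i+1}>Bu_i$, increase $i$ by one. All $u_i$ are less than $B^k$, so this happens at most $k-1$ times. We end with an index $i<m$ such that $u_i\geq1$ and $u_{i+1}\leq Bu_i$.

Let $\lambda$ be the power of $B$ with $\lambda\leq u_i<B\lambda$. Let $s$ be a multiple of $\lambda$ in $[s_{i-1},s_i]$, and let $t:=s+4B^2\lambda$. Then $(s,t)\in\cP$ and $\max(s_i,s_{i+1})\leq s+(B+1)u_i\leq t$. Let $z$ be the odd multiple of $2^s$ in $[e_{i-1}+2^s,\,e_{i-1}+3\cdot2^s)$, and set $a:=12\cdot2^s$ and $b:=12\cdot2^t$.

We have $z\leq e_i$ because $s\leq s_i$. We have $z-e_{i-2}<9\cdot2^s\leq a$ because $s_{i-1}\leq s$. Also $e_{i+1}-z\leq e_{i+1}-e_{i-1}<b$. Finally $2^s\leq z-d<9\cdot2^s$, so the cone scan satisfies $a\leq z-f(z)\leq9a$.

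\medskip\noindent\emph{Case II: $s_1>s_2>\cdots>s_{2k+2}$.}
Now write $u_i:=s_i-s_{i+1}$, and start with $i=2k+1$. As long as $u_{i-1}$ or $u_{i-2}$ exceeds $Bu_i$, replace $i$ by the corresponding index. Again this happens at most $k-1$ times. We end with an index $i\geq3$ such that $u_{i-1},u_{i-2}\leq Bu_i$.

Let $\lambda$ be the power of $B$ with $\lambda\leq u_i<B\lambda$, and let $s$ be a multiple of $\lambda$ in $[s_{i+1},s_i]$. The inner step has flat scans, with $\sigma=s_{i-2}$ in a growing run and $\sigma=s_i$ in a shrinking run. Take the flat scan for~$\lambda$, and let $t=\lambda(\lceil\sigma/\lambda\rceil+B^2)$ be its parameter. Then $t\geq s_i+B^2\lambda\geq s_{i-1}$, and
\[
t-s\leq(u_{i-2}+u_{i-1}+u_i)+\lambda+B^2\lambda\leq(3B^2+B+1)\lambda\leq4B^2\lambda.
\]
Hence $(s,t)\in\cP$. Let $z$ be the odd multiple of $2^s$ in $(e_i-2\cdot2^s,\,e_i]$, and set $a:=12\cdot2^t$ and $b:=12\cdot2^s$.

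We have $z\geq e_{i-1}$ because $s\leq s_i$. We have $e_{i+1}-z<8\cdot2^s\leq b$ because $s_{i+1}\leq s$. Also $z-e_{i-2}\leq e_i-e_{i-2}<a$. Finally $f(z)=d-a$ and $0\leq z-d\leq a$, so $a\leq z-f(z)\leq2a$. This proves the claim.

\medskip
Orient the pattern of the claim to the right if the run is growing, and to the left otherwise. Let the \emph{outer step} be the left endpoint of $I'_{3i+3}$. In a growing run it comes eight terms after the inner step, and in a shrinking run it comes seven terms before it. We take $\tau_{i_1}$ and $\tau_{i_2}$ to be these two steps, in increasing order. By~\eqref{eq:claim} we have $V_{3i-3}\subseteq Z\subseteq V_{3i}$ and $V_{3i+3}\subseteq U$.

By~\eqref{eq:side}, the interval $I'_{3i+3}$ lies in the outer site. Thus (i)--(iii) hold for the outer step if we take as its zone the part of the outer site up to that step. The inner step lies in~$Z$, so the anchor lies between the two steps.

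For the inner step we take the zone $D(Z,f(z))$. Properties (i) and (ii) follow from~\eqref{eq:claim}. The three intervals that follow the inner step are $I'_\ell,I'_{\ell+1},I'_{\ell+2}$, in some order, for some $\ell\in\{3i-6,3i-5\}$. Let $x\in I'_\ell$ and $y\in I'_{\ell+2}$. By~\eqref{eq:side} we have $V_\ell\subset x\vee y\subseteq V_{\ell+2}\subseteq Z$. Hence $x\vee y$ has height more than $e_{i-2}\geq z-a$ and is an inner witness, which proves~(iii).
\end{proof}

\section{An algorithm with constant migration}
\label{sec:alg}

For a set $J$ of jobs, let $p(J)$ be its total size. For a set $S$ of machines, let $J[S]:=\{j\in J:A_j\subseteq S\}$. We call $J$ \emph{$\theta$-feasible} if all its jobs have size at most~$\theta$ and $p(J[S])\leq\theta|S|$ for all~$S$. This can be tested with one maximum-flow computation, and the present jobs are always $\opt$-feasible.

\subsection{The algorithm for a known optimum}

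In this subsection we assume that the present jobs are always 1-feasible, and that the total size $P$ of all arriving jobs is at most~$3n$. We use Section~\ref{sec:patterns} with $L:=\lceil\log(3n)\rceil$ and $B:=\max(2,\lceil(\log L)^{1/k}\rceil)$. With $\Lambda$ and $h$ as in Lemmas~\ref{lem:few} and~\ref{lem:exists}, define
\[
q:=22(k+2),\quad H:=q(h+1),\quad Q:=40qH\Lambda,\quad K_1:=Q^2,\quad K_2:=Q,\quad\Delta:=Q^3.
\]
Thus $H=O(k^2)$ and $\Delta=O(k^{12}B^{12})$.

Every job keeps a queue of admissible machines and is assigned to the first machine in its queue. On arrival, its queue consists of one arbitrary admissible machine. Every machine keeps a collection of weighted stamps, which is initially empty. Stamps are never deleted, not even when the job that placed them departs. A machine is \emph{$K$-light} in a zone if its stamps that lie in the zone have total weight at most~$K$, and \emph{$K$-heavy} otherwise.

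After each update, as long as some machine has load more than~$\Delta$, we \emph{reset} such a machine. The resets are numbered $0,1,2,\ldots$, and these numbers are our time steps. A reset of machine~$v$ at step~$\tau$ \emph{evicts} all jobs that are on $v$ when the reset starts. The evicted jobs $j$ are handled one after the other, as follows.
\begin{enumerate}
\item Delete the first entry of the queue of~$j$.
\item If the queue is now empty, call $\tau$ a \emph{tick} of~$j$. The ticks of $j$ form an increasing sequence, which defines the stamp and the scans of~$\tau$. Do the following.
\begin{enumerate}[(a)]
\item For each scan of $\tau$ and each $K\in\{K_1,K_2\}$, \emph{select} a machine from $A_j$ that is $K$-light in the largest number of zones of the scan. Add the stamp of~$\tau$, with weight~$p_j$, to that machine.
\item Fill the queue with the machines that $j$ selected at its last eleven ticks, including this one, or at all its ticks if there are fewer.
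\end{enumerate}
\item Assign $j$ to the first machine in its queue, which may be $v$ again.
\end{enumerate}
A queue has at most $q$ entries, and at most $q$ stamps are placed per tick of a job. Between two consecutive ticks a job is evicted from every machine in its queue. Moreover, the zones of a scan are nested, so the zones in which a given machine is $K$-light form an initial segment of the scan. This gives the following observation.

\begin{observation}\label{obs:select}
Suppose job $j$, with ticks $\tau_0<\tau_1<\cdots$, selects machine $v$ at $\tau_i$ for some scan and some threshold~$K$.
\begin{enumerate}[(a)]
\item For each $i<i'\leq i+11$ such that $\tau_{i'}$ exists, $v$ is reset at a step in $I_{i'}$.
\item For each zone of the scan, either $v$ is $K$-light in the zone when it is selected, or all machines in $A_j$ are $K$-heavy in the zone from then on.
\end{enumerate}
\end{observation}

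To apply Lemma~\ref{lem:few} to heavy machines, we replace their stamps by a much smaller set of windows.

\begin{lemma}\label{lem:pierce}
If the stamps on machine $v$ have total weight~$w_v$, then there is a set $X_v(K)$ of at most $2w_v/K$ windows that contains a member of every zone in which $v$ is $K$-heavy.
\end{lemma}
\begin{proof}
Among the heavy tree zones $D(Z,e)$ that have not been met yet, pick one whose window $Z$ has minimum height, add $Z$ to the set, and repeat. If a zone picked later intersected this one, then it would contain~$Z$. Hence the picked zones are disjoint, and there are at most $w_v/K$ of them. Time zones are handled in the same way, each time adding the smallest right endpoint.
\end{proof}

\begin{lemma}\label{lem:core}
The algorithm performs fewer than $3n$ resets, and the total size of all evictions is at most $2HP$.
\end{lemma}
\begin{proof}
Consider the execution up to and including its $N$-th reset, for any $N\leq3n$. All time steps then lie in $[0,2^L)$. Let $F$ be the total size of the evictions so far, and let $R_v$ be the set of steps at which $v$ was reset. The stamps have total weight at most $qF$, and so
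\begin{equation}\label{eq:sizes}
\sum_v|R_v|=N\leq F/\Delta\qquad\mbox{and}\qquad\sum_v|X_v(K)|\leq2qF/K.
\end{equation}

Split the ticks of each job $j$ into disjoint groups of $h+1$ consecutive ticks, ignoring an incomplete last group. Call each group an \emph{episode} of weight~$p_j$, and let $E$ be the total weight of all episodes. Any $q$ consecutive evictions of a job include a tick, so
\begin{equation}\label{eq:episodes}
F\leq H(E+P).
\end{equation}
For each episode fix $\pi,i_1,i_2,Y_1,Y_2$ as in Lemma~\ref{lem:exists}. For $r=1,2$, let $v_r$ be the machine that the job selected at $\tau_{i_r}$ for threshold $K_r$ and a scan containing~$Y_r$. We bound $E$ by considering three types of episodes. Recall that each pattern has two orientations.

\medskip\noindent\emph{Type 1: $v_1$ was $K_1$-light in $Y_1$ when it was selected.}
Since $i_2+3\leq i_1+11$, Observation~\ref{obs:select}(a) and Lemma~\ref{lem:exists}(iii) show that $\cl(R_{v_1})$ contains a first and a second witness. So $\pi$ occurs in $R_{v_1}$, and we charge the episode to the pair $(v_1,\pi)$.

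Each episode charged to a pair $(v,\pi)$ placed its own stamp on $v$ when it made this selection, and that stamp lies in the first site of~$\pi$. Consider the episode that did so last. By Lemma~\ref{lem:exists}(ii) the stamps of all the others lie in its zone~$Y_1$, in which $v$ was $K_1$-light. Hence the weight charged to $(v,\pi)$ is at most $K_1+1\leq2K_1$. By Lemma~\ref{lem:few} and~\eqref{eq:sizes}, the episodes of Type~1 have total weight at most
\[
2K_1\cdot2\Lambda\cdot F/\Delta=4\Lambda F/Q.
\]

\noindent\emph{Type 2: the episode is not of Type 1, and $v_2$ was $K_2$-light in $Y_2$ when it was selected.}
By Observation~\ref{obs:select}(b) all admissible machines, including~$v_2$, are $K_1$-heavy in~$Y_1$. Hence $X_{v_2}(K_1)$ contains a first witness, by Lemma~\ref{lem:exists}(i). As before, $\cl(R_{v_2})$ contains a second witness. So $\pi$ occurs in $R_{v_2}\cup X_{v_2}(K_1)$, and we charge the episode to $(v_2,\pi)$. The argument above, applied to the second site, shows that a pair is charged at most~$2K_2$. The total weight of Type~2 is therefore at most
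\[
2K_2\cdot2\Lambda\cdot(F/\Delta+2qF/K_1)\leq12q\Lambda F/Q.
\]

\noindent\emph{Type 3: all other episodes.}
Now every $v\in A_j$ is $K_2$-heavy in both $Y_1$ and~$Y_2$, because $K_1\geq K_2$. Thus $A_j\subseteq S_\pi$, where $S_\pi$ is the set of machines $v$ such that $\pi$ occurs in $X_v(K_2)$.

Fix~$\pi$. The episodes of one job span disjoint time intervals, and an episode with oriented pattern $\pi$ spans the anchor of~$\pi$. Hence the episodes of Type~3 with oriented pattern $\pi$ belong to distinct jobs, and these jobs are all present at the anchor. By 1-feasibility their total weight is at most~$|S_\pi|$. Summing over~$\pi$, the total weight of Type~3 is at most
\[
\sum_\pi|S_\pi|\leq2\Lambda\sum_v|X_v(K_2)|\leq4q\Lambda F/Q.
\]

Together we get $E\leq20q\Lambda F/Q=F/(2H)$, so~\eqref{eq:episodes} gives $F\leq2HP$. It follows that $N\leq2HP/\Delta<3n$. Thus the execution never reaches $3n$ resets, and the bound on $F$ applies to all of it.
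\end{proof}

\subsection{Removing the assumptions}

We first allow arbitrarily long update sequences.

\begin{lemma}\label{lem:fixed}
Suppose the present jobs are always $\theta$-feasible, for a known value~$\theta$. Then we can maintain maximum load at most $\Delta\theta$ with migration $4H+1$.
\end{lemma}
\begin{proof}
Scale so that $\theta=1$. The present jobs then have total size at most~$n$. Whenever new jobs of total size at least $n$ have arrived since the last restart, we start a fresh copy of the algorithm and feed it the present jobs as arrivals. Each copy receives total size at most $2n+1\leq3n$, so Lemma~\ref{lem:core} applies to it. If the new jobs have total size~$P$, then the restarts move total size at most~$P$, and the evictions move at most $2H\cdot2P$.
\end{proof}

To follow the current optimum we divide the jobs into levels of geometrically increasing capacity, in the spirit of Westbrook~\cite{W}. Let $\mu\leq\opt$ be the smallest $\theta\geq0$ for which the present jobs are $\theta$-feasible. For each integer~$i$, \emph{level~$i$} holds a $2^i$-feasible set $J_i$ of jobs, which is scheduled by its own copy of the algorithm of Lemma~\ref{lem:fixed}.

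A job $j$ is \emph{inserted} into the lowest level $i$ for which $J_i\cup\{j\}$ is $2^i$-feasible. This level satisfies $2^i<2\mu$. After a departure we \emph{dissolve} all non-empty levels with $2^i\geq16\mu$: we first remove all their jobs, and then insert these jobs again one by one. Arrivals do not decrease~$\mu$, so after every update all non-empty levels satisfy $2^i<16\mu$. The load of any machine, summed over all levels, is therefore at most $32\Delta\cdot\opt$.

\begin{lemma}\label{lem:levels}
The total size of all re-insertions is at most one sixth of the total size of the jobs that have departed.
\end{lemma}
\begin{proof}
Consider a moment at which level $i$ is dissolved, and put $\theta:=2^{i-1}$. At this moment $\mu\leq\theta/8$. Consider the period since level $i$ last became non-empty. Level $i-1$ was not dissolved earlier in this period, since level $i$ would have been dissolved with it. Let $J^*$ be the set of jobs that belonged to level $i-1$ at some point in the period.

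Each job $j\in J_i$ has $p_j\leq\theta/8$, and it did not fit into level $i-1$ when it was inserted. Let $J^j\subseteq J^*$ be the content of level $i-1$ at that time. Then there is a set $S_j\supseteq A_j$ with $p(J^j[S_j])>\theta|S_j|-\theta/8$. Let $S$ be the union of the sets~$S_j$. We claim that $p(J^*[S])\geq\frac78\theta|S|$.

To see this, build $S$ by adding one set $S_j$ at a time to the current union~$S'$, skipping the sets contained in~$S'$. Since $J^j$ is $\theta$-feasible, the jobs in $J^j[S_j]\setminus J^j[S_j\cap S']$ have total size more than
\[
\theta|S_j\setminus S'|-\theta/8\geq\tfrac78\theta|S_j\setminus S'|.
\]
None of these jobs is in $J^*[S']$, and the claim follows.

The present jobs whose admissible set lies in $S$ have total size at most $\mu|S|\leq\frac18\theta|S|$. This has two consequences. First, $p(J_i)\leq\frac18\theta|S|$. Second, jobs of total size at least $\frac68\theta|S|$ departed from level $i-1$ during the period. We charge the re-insertion of $J_i$ to these departures. Different periods of level $i$ are disjoint, so no departure is charged twice.
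\end{proof}

\begin{theorem}\label{thm:upper}
For every integer $k\geq1$ there is a deterministic polynomial-time algorithm for load balancing of temporary jobs with restricted assignment that is $O(k^{12}(\log\log n)^{1/k})$-competitive and has migration $O(k^2)$.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:fixed} and~\ref{lem:levels}, the migration is at most $\frac16+\frac76(4H+1)=O(k^2)$. The competitive ratio is $32\Delta=O(k^{12}(\log\log n)^{12/k})$. Each copy of the basic algorithm performs fewer than $3n$ resets, and a selection only sums stamp weights over $O(n)$ zones per machine, so the running time is polynomial. Replacing $k$ by $12k$ gives the theorem.
\end{proof}

\section{A lower bound}
\label{sec:lb}

We now show that the power of $\log\log n$ in Theorem~\ref{thm:upper} is necessary. The idea is to \emph{inspect} each machine at a few fixed times, in such a way that a job can escape the inspections only by moving. The notation in this section is independent of the previous sections.

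\mypara{The construction.}
Fix integers $T\geq4$ and $B\geq2$. The complete $B$-ary tree of depth $T$ has $R\leq2B^T$ nodes. Number them $R,R-1,\ldots,1$ in preorder. For a leaf $y\in\{1,\ldots,B\}^T$ and $1\leq\ell\leq T$, define $g_\ell(y):=4^r$, where $r$ is the number of the ancestor of $y$ at depth~$\ell$. Put $g_{T+1}(y):=0$. Then $g_\ell(y)$ depends only on $y_1,\ldots,y_\ell$, and $g_{\ell+1}(y)\leq g_\ell(y)/4$. Moreover, for $\ell<T$,
\begin{equation}\label{eq:preorder}
g_\ell(y')\leq g_{\ell+1}(y)/4\qquad\mbox{if $y$ and $y'$ first differ in coordinate $\ell$, and $y_\ell<y'_\ell$.}
\end{equation}

Let $G:=4^R$. A \emph{type} is a pair $(y,D)$ with an integer $D\in[2G,3G)$. Its \emph{levels} are the numbers $u_\ell:=D-g_\ell(y)$, which satisfy $G\leq u_1<\cdots<u_{T+1}<3G$. For $1\leq\ell<T$, the \emph{$\ell$-th class} of the type is the triple $(\ell,y_{-\ell},E)$, where $y_{-\ell}$ is $y$ without its $\ell$-th coordinate and $E:=u_{\ell+2}$. There are $B^TG$ types and at most $2TB^{T-1}G$ classes. For each class $\gamma=(\ell,y_{-\ell},E)$ we create $2^E$ machines $(\gamma,\xi)$, with $0\leq\xi<2^E$.

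The update sequence consists of \emph{rounds}, one for each node of a complete binary tree of height $L:=3G$, taken in postorder. Number the leaves of this tree $0,\ldots,2^L-1$ from left to right, and let $x^u$ be the ancestor of leaf $x$ at height~$u$. For each leaf $x$ and each type there is one job of unit size. It has $T-1$ admissible machines: if $\gamma=(\ell,y_{-\ell},E)$ is the $\ell$-th class of its type, then its \emph{$\ell$-th machine} is $(\gamma,\,x\bmod2^E)$.

The life of this job consists of $T-1$ \emph{stages}. Stage $\ell$ comprises the rounds after $x^{u_\ell}$, up to and including $x^{u_{\ell+1}}$. Between two rounds we first perform the departures and then the arrivals. The total number of jobs is $m:=2^LB^TG$.

\begin{lemma}\label{lem:opt}
We have $\opt\leq1$ at all times.
\end{lemma}
\begin{proof}
It suffices to consider the jobs present in a round~$w$. Assign every job in stage $\ell$ to its $\ell$-th machine. For such a job, with leaf~$x$, the height $\eta$ of the lowest common ancestor of $x$ and $w$ satisfies $u_\ell<\eta\leq u_{\ell+1}$.

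Suppose two distinct jobs are assigned to the same machine, of class $(\ell,y_{-\ell},E)$. Both have $\eta<E$, so both leaves lie below the ancestor of $w$ at height~$E$. The leaves are congruent modulo~$2^E$, so they are equal, and the two jobs have the same~$\eta$. The class and the coordinate $y_\ell$ together determine the type. Hence the two types $(y,D)$ and $(y',D')$ have, say, $y_\ell<y'_\ell$. By~\eqref{eq:preorder} their levels satisfy
\[
u_{\ell+1}=E-g_{\ell+1}(y)+g_{\ell+2}(y)\leq E-\tfrac34g_{\ell+1}(y)<E-g_\ell(y')\leq u'_\ell.
\]
This contradicts $u'_\ell<\eta\leq u_{\ell+1}$.
\end{proof}

Consider a machine $(\gamma,\xi)$ with $\gamma=(\ell,y_{-\ell},E)$. For $i<\ell$ the value $g_i=g_i(y)$ is determined by~$\gamma$. We inspect this machine in every round whose node has height at least~$E$. We also inspect it in round $x^{E-g_i/2}$, for each $1\leq i<\ell$ and each leaf $x\equiv\xi\pmod{2^E}$.

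\begin{lemma}\label{lem:inspect}
There are at most $2T^2m/B$ inspections. During any three consecutive stages of a job, each of its admissible machines is inspected.
\end{lemma}
\begin{proof}
Fewer than $2^{L-E+1}$ nodes have height at least~$E$. Hence the machines of one class receive at most $2\cdot2^L$ inspections of the first kind, and at most $(T-2)2^L$ of the second kind. Summing over the classes gives at most $T2^L\cdot2TB^{T-1}G=2T^2m/B$ inspections.

For the second statement we show that the $\ell$-th machine of a job is inspected in each stage $i\notin\{\ell,\ell+1\}$. If $i\geq\ell+2$, then the last round of stage $i$ has height $u_{i+1}>E$. If $i<\ell$, then $g_{i+1}\leq g_i/2+g_{\ell+2}<g_i$. Since $E=D-g_{\ell+2}$, this means that $u_i<E-g_i/2\leq u_{i+1}$. So round $x^{E-g_i/2}$ belongs to stage~$i$.
\end{proof}

\begin{theorem}\label{thm:lower}
Let $\rho\geq1$ be an integer. Any algorithm with migration $\rho$ has competitive ratio $\Omega((\log\log n)^{1/(3\rho+7)}/\rho^2)$. This holds even if all jobs have unit size and $O(\rho)$ admissible machines, and the algorithm knows all updates in advance.
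\end{theorem}
\begin{proof}
Take $T:=3\rho+7$, and split the stages of each job into $\rho+2$ groups of three consecutive stages. By Lemma~\ref{lem:inspect}, in each group the job is either reassigned or found on a machine that is being inspected. By Lemma~\ref{lem:opt}, a $c$-competitive algorithm has at most $c$ jobs on an inspected machine. Hence
\[
(\rho+2)m\leq\rho m+c\cdot2T^2m/B,
\]
and so $c\geq B/T^2$.

The number of machines is at most $2TB^{T-1}G\cdot2^{3G}\leq2^{6G}$, and $\log(6G)\leq3+4B^T\leq5B^T$. We can therefore take $B:=\lfloor(\frac15\log\log n)^{1/T}\rfloor$ and leave the remaining machines unused. If this value is less than~2, then the theorem follows from $c\geq1$.
\end{proof}

Combining the two theorems determines the trade-off up to the exponents.

\begin{corollary}
For every sufficiently large constant~$\rho$, the optimal competitive ratio with migration $\rho$ is $(\log\log n)^{\Theta(1)}$. The smallest integer $r$ for which there is an $r$-competitive algorithm with migration $r$ is $(\log\log\log n)^{\Theta(1)}$.
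\end{corollary}
\begin{proof}
The first statement is immediate. For the second, Theorem~\ref{thm:upper} with $k=\lceil\log\log\log n\rceil$ gives $r=O((\log\log\log n)^{12})$, and Theorem~\ref{thm:lower} gives $r\log(2r)=\Omega(\log\log\log n)$.
\end{proof}

\section{Concluding remarks}

We have shown that constant migration reduces the competitive ratio for temporary jobs with restricted assignment to an arbitrarily small power of $\log\log n$, and no further. The constants in our algorithm are very large, and we made no attempt to optimize them.

Three questions remain. First, for migration $\rho$ the best exponent lies between $\Omega(1/\rho)$ and $O(1/\sqrt\rho)$. The gap arises because a job needs $\Theta(k)$ scans to anticipate a pattern. Second, our algorithm never attains a constant ratio, and we do not know whether this is possible online with migration polynomial in $\log\log\log n$. Third, our lower bound also binds offline algorithms. It therefore does not rule out a constant ratio with constant migration against the weaker benchmark of an offline schedule that never moves a job.

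\end{document}
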